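\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,bm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\E}{\mathbb E}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\ii}{\mathrm i}
\newcommand{\dd}{\mathrm d}
\newcommand{\OO}{\mathrm O}
\newcommand{\V}{\mathcal V}
\newcommand{\cE}{\mathcal E}
\newcommand{\sD}{\mathsf D}
\newcommand{\bG}{\mathbf G}
\newcommand{\bT}{\widetilde{\mathbf T}}
\newcommand{\bR}{\widetilde{\mathbf R}}
\newcommand{\tS}{\widetilde S}
\newcommand{\tT}{\widetilde T}
\newcommand{\tR}{\widetilde R}
\DeclareMathOperator{\tr}{Tr}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\diag}{diag}
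\DeclareMathOperator{\cov}{Cov}
\DeclareMathOperator{\var}{Var}

\title{Mesoscopic eigenvalue density correlations of the Anderson model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We compute the eigenvalue density correlations of the Anderson model on the discrete torus in dimensions two and three. The potential is Gaussian with small strength $\lambda$, the side length is any power of $1/\lambda$ exceeding the mean free path, and the Fermi surface is convex. On every energy scale between the level spacing and the scattering rate, we prove that linear eigenvalue statistics are asymptotically Gaussian, with the covariance predicted by Altshuler and Shklovskii in 1986. Below the Thouless energy this is the Wigner-Gaudin-Mehta-Dyson law of the GOE. Above it, the correlations follow a power law that depends on the dimension. One formula describes both regimes and the crossover. The proof follows the Green function as the potential is switched on. Its main ingredients are a Wick rule for the fourth moments of the Green function and a decomposition of the log-determinant into a martingale and a part that is analytic on a larger scale.
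\end{abstract}

\section{Introduction}

\subsection{Spectral statistics of disordered conductors}
The correlations between the eigenvalue densities of a random matrix at two energies $x\ne y$ are measured by the connected two-point function $p(x,y)$. For a real symmetric Wigner matrix, He and Knowles \cite{HK2} computed $p$, averaged over mesoscopic windows, at all mesoscopic separations. To leading order they found
\begin{equation}\label{wgmd}
p(x,y)\approx-\frac1{\pi^2(x-y)^2}\,,
\end{equation}
which is the tail of the Wigner-Gaudin-Mehta-Dyson (WGMD) statistics. Thus, in a mean-field model, the WGMD law fails only on the macroscopic scale.

The question of how far \eqref{wgmd} extends comes from the physics of small metallic samples, where the expected answer is different. A particle needs a certain time to diffuse across the sample. The inverse of this time is the \emph{Thouless energy} $E_c$. Altshuler and Shklovskii \cite{AS} predicted that \eqref{wgmd} holds only for $|x-y|\ll E_c$, and that in general each mode of the diffusion equation contributes one term to $p$. In this paper we prove their prediction for the standard model of a disordered conductor \cite{And}.

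\subsection{Results}
\begin{definition}
Let $d\in\{2,3\}$, $\Lambda:=(\Z/L\Z)^d$ and $N:=L^d$. The \emph{Anderson Hamiltonian} is the $N\times N$ matrix
\[
H:=H_0+\lambda V\,,
\]
where $H_0$ is the nearest-neighbour adjacency matrix of $\Lambda$, and $V$ is diagonal with independent standard Gaussian entries.
\end{definition}

The symbol of $H_0$ is $e(k):=2\sum_j\cos k_j$. We fix an energy $E$ with
\begin{equation}\label{energy}
2d-4<|E|<2d\,,
\end{equation}
so that the Fermi surface $\{e=E\}$ is strictly convex. For $d=2$ this only excludes the centre and the edges of the band. With $\dd k$ the normalized measure on $(\R/2\pi\Z)^d$, define the density of states, the mean square velocity and the Drude diffusion constant by
\[
\varrho_E:=\int\delta(e-E)\,\dd k\,,\qquad \mathsf v_E^2:=\frac1{\varrho_E}\int|\nabla e|^2\delta(e-E)\,\dd k\,,\qquad \sD:=\frac{\mathsf v_E^2}{2\pi d\varrho_E\lambda^2}\,.
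\]
The Thouless energy is $E_c:=\sD(2\pi/L)^2$. The heat trace of the diffusion is
\[
\mathcal P(u):=\sum_{q\in\frac{2\pi}L\Z^d}e^{-\sD q^2|u|}\,.
\]
To an energy scale $\eta$ we associate the diffusion length $\ell_\eta$ and the number of active diffusion modes $\nu_\eta$, defined by
\[
\ell_\eta:=(\lambda^2\eta)^{-1/2}\,,\qquad \nu_\eta:=1+(L/\ell_\eta)^d\asymp1+(\eta/E_c)^{d/2}\,.
\]
We write $\hat f(u):=\int f(x)e^{-\ii ux}\dd x$.

\begin{theorem}\label{thm:main}
Fix $0<\tau<1$, an energy $E$ satisfying \eqref{energy}, and real $f,g\in C_c^\infty(\R)$. There is $c=c(\tau,E)>0$ such that the following holds as $\lambda\to0$. Suppose that
\begin{equation}\label{scales}
\lambda^{-2-\tau}\le L\le\lambda^{-1/\tau}\,,\qquad \lambda^{-\tau}L^{-d}\le\eta\le\lambda^{2+\tau}\,,
\end{equation}
and set $X_\omega(f):=\tr f\big((H-E-\omega)/\eta\big)$. Then for $|\omega|\le\lambda^{-c}\eta$ we have
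\begin{equation}\label{AS}
\cov\big(X_\omega(f),X_0(g)\big)=\frac1{2\pi^2}\int_\R|u|\,\mathcal P(u/\eta)\,e^{-\ii u\omega/\eta}\hat f(u)\overline{\hat g(u)}\,\dd u+\OO(\lambda^c\nu_\eta)\,.
\end{equation}
Moreover, if $f\neq0$ then $\var X_0(f)\asymp\nu_\eta$, and $(X_0(f)-\E X_0(f))/\sqrt{\var X_0(f)}$ converges in law to a standard Gaussian.
\end{theorem}

When the two test functions have disjoint supports, the main term of \eqref{AS} is their integral against the kernel
\begin{equation}\label{kernel}
\Upsilon(x-y):=\frac1{\pi^2}\re\sum_{q\in\frac{2\pi}L\Z^d}\frac1{(\sD q^2-\ii(x-y))^2}\,.
\end{equation}
Informally, therefore, $p(x,y)\approx\Upsilon(x-y)$. This is the formula of \cite{AS}. We comment on its regimes and on the hypotheses.
\begin{enumerate}
\item For $\eta\ll E_c$ only the mode $q=0$ contributes, and \eqref{kernel} reduces to \eqref{wgmd}. The variance tends to $\frac1{2\pi^2}\int|u||\hat f|^2$, exactly as for the GOE \cite{HK1}, although $H$ has only $N$ random entries.
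\item For $\eta\gg E_c$ the sum over $q$ becomes an integral, and
\[
\var X_0(f)\sim\frac1{2\pi^2}\Big(\frac{L^2\eta}{4\pi\sD}\Big)^{d/2}\int|u|^{1-d/2}|\hat f(u)|^2\dd u\,.
\]
For $d=3$ the kernel is $\Upsilon(\omega)\sim L^3/(8\sqrt2\,\pi^3\sD^{3/2}|\omega|^{1/2})$. It is positive, so the correlations change sign around the Thouless energy. For $d=2$ the limiting fluctuation field is white noise.
\item Up to the factors $\lambda^{\pm\tau}$, the range of $\eta$ is the whole range in which the formula is predicted. It extends from the level spacing $L^{-d}$ to the scattering rate $\lambda^2$. The lower bound on $L$ says that the sample is larger than the mean free path.
\item The ratio $\omega/\eta$ is limited to a small power of $1/\lambda$, whereas in \cite{HK2} it is essentially arbitrary. Since $\eta$ is free, all separations in the range (iii) of the previous item are nevertheless covered. We do not treat fixed $\lambda$, non-Gaussian potentials, or nonconvex Fermi surfaces.
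\end{enumerate}

We now turn to earlier work. Formulas of Altshuler-Shklovskii type were first proved by Erd\H os and Knowles \cite{EK1,EK2}, for random band matrices of band width $W$ and on scales $\eta\gg W^{-d/3}$. Delocalization and bulk universality for band matrices were later established in \cite{YY,DYYY2,DYYY3,ER}. For block versions of the Anderson model see \cite{TYY,Fu}. All of these models have many random entries in each row.

For the Anderson model itself, the local statistics are Poisson in the localized regime \cite{Min}. At weak disorder, Erd\H os, Salmhofer and Yau \cite{ESY} proved quantum diffusion slightly beyond the scattering time. Black, Drogin and Hern\'andez \cite{BDH} proved that the Green function is diffusive down to $\eta=\lambda^{2+\kappa_d}$, with $\kappa_2=2/13$ and $\kappa_3=2/9$. The recent preprints \cite{OA1,OA2} address the spectral type in infinite volume for a uniform potential. None of these works computes mesoscopic eigenvalue correlations. To our knowledge, \eqref{AS} was not known for the Anderson model on any mesoscopic scale.

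\subsection*{Conventions}
The basic parameter is $\lambda\to0$, and $L$ and $\eta$ may depend on it. We abbreviate $t:=\lambda^2$. The constants $c,C>0$ may change from line to line and may depend on $\tau$ and $E$. The covariance $\cov(X,Y)=\E XY-\E X\,\E Y$ is bilinear, and $\var X=\cov(X,\bar X)$.

\section{Outline of the proof}
Let $G(z):=(H-z)^{-1}$. We deduce Theorem \ref{thm:main} from a statement about a high power of $G$. For $k\in\mathbb N$ and $\kappa>0$ set
\[
\Phi(z):=(\im z)^k\tr G(z)^k\,,\qquad \zeta:=\lambda^{-\kappa}\,,\qquad \mathbf D:=\{z:|\re z-E|\le\zeta\eta,\ \eta/\zeta\le\im z\le\zeta\eta\}\,.
\]
With $y_j:=\im z_j$, define
\begin{equation}\label{K}
\mathcal K(z_1,z_2):=\frac{2(y_1y_2)^k}{(k-1)!^2}\int_0^\infty u^{2k-1}\mathcal P(u)e^{\ii u(z_1-\bar z_2)}\dd u=\frac{2(2k-1)!}{(k-1)!^2}\sum_q\frac{(y_1y_2)^k}{(\sD q^2-\ii(z_1-\bar z_2))^{2k}}\,.
\end{equation}

\begin{theorem}\label{thm:green}
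Assume \eqref{energy} and \eqref{scales}. Fix $\kappa>0$ small enough, and then fix $k$ large enough. There is $c>0$ such that, uniformly in $z_1,z_2\in\mathbf D$,
\[
\cov\big(\Phi(z_1),\overline{\Phi(z_2)}\big)=\mathcal K(z_1,z_2)+\OO(\lambda^c\nu_\eta)\,,\qquad \cov\big(\Phi(z_1),\Phi(z_2)\big)=\OO(\lambda^c\nu_\eta)\,.
\]
Moreover, let $X=\re\int\Phi\,\dd\mathfrak m$, where $\mathfrak m$ is a deterministic complex measure on $\mathbf D$ of total variation at most $\zeta$. If $\var X/\nu_\eta$ has a finite limit, then $(X-\E X)/\sqrt{\nu_\eta}$ converges in law to a centred Gaussian with that variance.
\end{theorem}

We realize $\lambda V$ as the value at time $t$ of a diagonal Brownian motion $B_s$, and we move the spectral parameter along a characteristic curve. This method was used for Wigner matrices in \cite{SW,Bou} and for band matrices in \cite{DY,YY}. The proof has three steps.

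\emph{A Wick rule.} The matrix $T=(|G_{xy}|^2)$ approximately solves $\dot T=T^2$, and it stays close in operator norm to a deterministic diffusion propagator $\Theta$. Its entries do not concentrate, because the noise is diagonal and involves no spatial averaging. However, the drift of $\sum_{x,y}|G_{xy}|^4$ is essentially $4\tr T^3$, and this trace can be computed from the operator norm estimate. This gives $\sum_{x,y}|G_{xy}|^4\approx2\tr\Theta^2$, up to short-range terms. The factor $2$ is the one that distinguishes the GOE from the GUE.

\emph{Separation of scales.} For $d=3$, the fluctuation of $G_{xx}$ is dominated by terms that are much larger than those responsible for \eqref{AS}. These terms vary slowly in $z$. To isolate them, we condition on the potential shortly before time $t$ and restart the flow with a site-dependent characteristic. This leads to
\[
\log\det(H-z)=\text{(a function analytic on the scale $\zeta^2\eta$)}+\text{(a martingale)}+\text{(a small error)}\,.
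\]
Taking $k$ derivatives removes the first term, and the Wick rule gives the bracket of the second. The smoothness of the density of states plays a related role in \cite{HK2}.

\emph{Extensivity.} The error above is small only if $L$ is not much larger than $\ell_\eta$. We show that $G$ decays beyond the distance $\ell_\eta$. Hence the cumulants of $\Phi$ are proportional to the volume, and they can be computed on a small torus.

Section \ref{sec:prelim} collects the tools. Section \ref{sec:green} proves Theorem \ref{thm:green} from two a priori estimates, Propositions \ref{prop:key} and \ref{prop:decay}. Section \ref{sec:general} deduces Theorem \ref{thm:main}. The a priori estimates are proved in Section \ref{sec:est}. We regard them as auxiliary, and include their proofs since we have no reference covering our range of parameters. The equation for $T$ goes back to \cite{EKYY}, and the role of the $\ell^4$ norm of $G$ in the Anderson model was identified in \cite{BDH}. Appendix \ref{sec:free} treats the free Green function.

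\section{Preliminaries}\label{sec:prelim}

We identify vectors with diagonal matrices. For a matrix $A$, we write $\diag A$ for its diagonal and $A_x$ for its $x$th column. The entrywise product is $\circ$. The pairing $\langle\phi,\psi\rangle:=\sum_x\phi_x\psi_x$ is bilinear. We write $\|\cdot\|$ for the Euclidean and operator norms, $\|\cdot\|_p$ for the entrywise $\ell^p$ norm (so that $\|A\|_2$ is the Hilbert-Schmidt norm), and $\|\cdot\|_{(3)}$ for the Schatten $3$-norm. The distance $|x-y|$ on $\Lambda$ is the periodic sup-distance. A translation invariant matrix $A$ has eigenvalues $\hat A(q)$, where $q\in\frac{2\pi}L\Z^d\cap(-\pi,\pi]^d$.

An event holds \emph{with overwhelming probability} (w.o.p.) if its complement has probability $\OO(\lambda^K)$ for all $K$. A quantity is \emph{negligible} if it is $\OO(\lambda^K)$ for as large a $K$ as we wish. We write $X\prec Y$ or $X=\OO_\prec(Y)$ if $|X|\le\lambda^{-\epsilon}Y$ w.o.p.\ for every $\epsilon>0$. All our random variables have moments bounded by powers of $1/\lambda$. Therefore $\prec$ with a deterministic right-hand side is equivalent to the corresponding moment bounds, and is preserved by conditional expectations. By a grid argument, bounds on Green functions hold simultaneously in the time and the spectral parameter.

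The \emph{rate} of a martingale $Z=\int\sum_vZ^v\dd B_v$ is $\sum_v\|Z^v\|^2$ if $Z$ is a scalar or a vector. If $Z$ is an $N\times N$ matrix, it is $\|\sum_vZ^v(Z^v)^*\|+\|\sum_v(Z^v)^*Z^v\|$. If the rate is bounded by a deterministic function $r$ up to a stopping time, then up to that time
\begin{equation}\label{mart}
\sup_{u\le s}\|Z_u\|\prec\Big(\int_0^sr\Big)^{1/2}\,.
\end{equation}
This is the Burkholder-Davis-Gundy inequality in the first case, and the matrix Freedman inequality \cite{Tro,BGM} in the second. We use it without further mention, at logarithmically many times $s$.

Set
\[
\V_\eta:=\nu_\eta/\eta^2=\eta^{-2}+N\lambda^d\eta^{d/2-2}\,.
\]
Since $d\le3$, the function $\eta^{1/2}\V_\eta$ is nonincreasing. Also $Nt\le N\lambda^{2d-4}\asymp\V_t$.

\subsection{The free Green function}
Fix compact intervals $I'\subset I$ in the set \eqref{energy}, with $E$ interior to $I'$ and $I'$ interior to $I$. For a large constant $C_0$, let $\mathbf W:=\{w:\re w\in I,\ t/C_0\le\im w\le C_0t\}$. For $w\in\mathbf W$ define
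\[
M:=(H_0-w)^{-1}\,,\qquad m:=M_{00}\,,\qquad\gamma:=\im w\,,\qquad S:=M\circ\bar M\,,\qquad\tS:=M\circ M\,.
\]
Note that $\|S\|=\hat S(0)=\im m/\gamma$. We use the envelope
\[
\Pi_{xy}:=(1+|x-y|)^{1-d}\exp\big(-t|x-y|/\log^2\lambda\big)\,.
\]

\begin{lemma}\label{lem:free}
Let $w,w'\in\mathbf W$ with $|w-w'|\le Ct$, and let $\varrho,\mathsf v$ be evaluated at $\re w$.
\begin{enumerate}
\item[(i)] $|m|+|\partial_wm|\le C$ and $\im m=\pi\varrho+\OO(t)$.
\item[(ii)] $|M_{xy}|^2+(1+|x-y|)^{-2}|\partial_wM_{xy}|^2\prec\Pi_{xy}$.
\item[(iii)] $\hat S(0)-\hat S(q)\ge ct^{-1}\min\{1,q^2/t^2\}$ and $\hat S(q)\prec t^{-1}(t/|q|)^c$.
\item[(iv)] $\|M(w)\circ M(w')\|\le t^{-1+c}$.
\item[(v)] $\sum_x(q\cdot x)^2|M_{0x}|^2=\frac{\pi\varrho\mathsf v^2q^2}{2d\gamma^3}(1+\OO(t))$, where $x\in(-L/2,L/2]^d$.
\end{enumerate}
\end{lemma}

The proof is in Appendix \ref{sec:free}. Direct summation gives $\sum_y\Pi_{xy}^2\prec1$, $\sum_y\Pi_{xy}^{3/2}\prec\lambda^{d-3}$ and $\sum_y|x-y|^n\Pi_{xy}\prec t^{-n-1}$. By the Hausdorff-Young inequality, a translation invariant $A$ with $A_{xy}\prec\Pi_{xy}$ therefore satisfies
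\begin{equation}\label{HY}
\|A\|\prec1/t\,,\qquad\|A\|_{(3)}^3\prec\V_t/t\,,\qquad\|A^2\|_2^2\prec\V_t/t^2\,.
\end{equation}

\subsection{The flow}
Let $B_s$ be a vector of independent standard Brownian motions with filtration $\mathcal F_s$. Set $H_s:=H_0+B_s$, and take $H=H_t$. The \emph{characteristic} starting from $w\in\mathbf W$ is $z_s:=w-sm$, and we write $\eta_s:=\im z_s$. Set
\[
G=G_s:=(H_s-z_s)^{-1}\,,\qquad\xi:=\diag G-m\,.
\]
We usually omit the time index. The matrix $G$ is symmetric, it equals $M$ at time $0$, and It\^o's formula gives
\begin{equation}\label{flow}
\dd G=-G\,\dd B\,G+G\xi G\,\dd s\,.
\end{equation}
By Lemma \ref{lem:free}(i) and the contraction principle, the equation $z=w-tm(w)$ has a holomorphic solution $w(z)$ with $|w'(z)|\le2$ for $\re z$ within $2t$ of $I'$ and $-ct\le\im z\le2t$. It lies in $\mathbf W$, at distance at least $ct$ from the boundary. For $\im z>0$, the corresponding characteristic ends at $G_t=G(z)$.

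The \emph{diffusion propagator} $\Theta=\Theta_s:=S(1-sS)^{-1}$ satisfies $\dot\Theta=\Theta^2$ and $\hat\Theta(0)=\im m/\eta_s$. Since $1-s\hat S(0)=\eta_s/\gamma$, Lemma \ref{lem:free}(iii) gives
\begin{equation}\label{denom}
1-s\hat S(q)\ge ct^{-1}\big(\eta_s+\min\{t,q^2/t\}\big)\,.
\end{equation}
So $|\hat\Theta|\le C/(\eta_s+q^2/t)$ for $|q|\le t$, and $|\hat\Theta|\le C|\hat S|$ otherwise. Using $\Theta-S=sS\Theta$, \eqref{HY} and $d<4$, we get
\begin{equation}\label{Theta}
\|\Theta-S\|_2^2\prec\V_{\eta_s}\,,\qquad\|\Theta\|_{(3)}^3\prec\V_{\eta_s}/\eta_s\,.
\end{equation}

\subsection{Inequalities for Green functions}
We often use the Schur test in the following form. The norm of $A\circ A'$ on each $\ell^p$ is at most the product of the largest Euclidean norms of the rows and columns of $A$ and of $A'$.

\begin{lemma}\label{lem:ineq}
Let $G$ be the Green function of a real symmetric matrix at a point with imaginary part $\eta>0$. Suppose that $\max_x\im G_{xx}\le C$. Then $\|G_x\|^2=\im G_{xx}/\eta\le C/\eta$, and for any vector $\psi$ and matrix $K$,
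\begin{gather}
\|G\psi\|_4^2\le C\eta^{-3/2}\|\psi\|^2\,,\qquad\|\diag(GKG)\|\le C\eta^{-1/2}\|KG\|_2\le C\eta^{-3/2}\|K\|_2\,,\label{basic}\\
\|GKG\|_4\le\eta^{-1}\|K\|\,\|G\|_4\,.\label{majorant}
\end{gather}
\end{lemma}
\begin{proof}
The Ward identity $G^*G=\im G/\eta$ gives the first claim. Then \eqref{basic} follows from $\|\phi\|_4^2\le\|\phi\|_2\|\phi\|_\infty$ and Cauchy-Schwarz. For \eqref{majorant} we use the Hardy-Littlewood majorant argument. Let $\mathbf e:=\sum_x\delta_x^{\otimes4}$, so that $\|A\|_4^4=\langle\mathbf e,(A\otimes A\otimes\bar A\otimes\bar A)\mathbf e\rangle$. Write $GKG=|G|K'|G|$, where $|G|=(G^*G)^{1/2}$ is real and $\|K'\|=\|K\|$. Then
\[
\|GKG\|_4^4\le\|K\|^4\big\||G|^{\otimes4}\mathbf e\big\|^2=\|K\|^4\eta^{-4}\|\im G\|_4^4\,.\qedhere
\]
\end{proof}

Next, let $G_1,G_2$ be Green functions along two characteristics, or complex conjugates of such. By \eqref{flow}, the matrix $A:=G_1\circ G_2$ satisfies
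\begin{equation}\label{dA}
\dd A=\big(A^2+(G_1\xi_1G_1)\circ G_2+G_1\circ(G_2\xi_2G_2)\big)\dd s-\sum_v\big(G_{1,v}G_2G_{1,v}+G_{2,v}G_1G_{2,v}\big)\dd B_v\,.
\end{equation}
Here the columns $G_{j,v}$ act as diagonal matrices.

\begin{lemma}\label{lem:had}
Let $\eta_s$ be the smaller of the two imaginary parts, and let $\sigma\le\lambda^{c}$ be deterministic. Suppose that, up to a stopping time, $\|\xi_j\|_\infty\le\sigma^{1/4}$ and $\max_x\|G_{j,x}\|_4^4\le\sigma/\eta_s$ for $j=1,2$. Then up to that time
\begin{equation}\label{riccati}
\Big\|A_s-A_0-\int_0^sA_u^2\,\dd u\Big\|\prec\sigma^{1/4}/\eta_s\,.
\end{equation}
If neither factor is conjugated and $|w_1-w_2|\le Ct$, then $\|A_s\|\prec(\sigma^{1/4}+t^c)/\eta_s$.
\end{lemma}
\begin{proof}
By the Schur test, the terms of \eqref{dA} containing $\xi_j$ have norm at most $C\sigma^{1/4}\eta_s^{-2}$. The noise coefficients are symmetric matrices. By \eqref{basic},
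\begin{align*}
\sum_v\|G_{1,v}G_2G_{1,v}\psi\|^2&=\sum_{x,v}|G_{1,xv}|^2|(G_1\psi G_2)_{vx}|^2\\
&\le\sum_x\|G_{1,x}\|_4^2\|G_1\psi G_{2,x}\|_4^2\le C\sigma^{1/2}\eta_s^{-3}\|\psi\|^2\,.
\end{align*}
This proves \eqref{riccati}. For the last claim, let $\varepsilon:=\lambda^{-\epsilon}(\sigma^{1/4}+t^c)\ll1$. As long as $\|A\|\le2\varepsilon/\eta_s$, Lemma \ref{lem:free}(iv) and \eqref{riccati} give $\|A\|\le(\varepsilon+C\varepsilon^2)/\eta_s$. We conclude by continuity.
\end{proof}

\section{Correlation of Green functions: proof of Theorem \ref{thm:green}}\label{sec:green}
Along a characteristic, define
\[
T:=G\circ\bar G\,,\qquad\tT:=G\circ G\,,\qquad R:=G-M\,,\qquad\Xi:=\sum_{x,y}\big(|R_{xy}|^4+\Pi_{xy}|R_{xy}|^2\big)\,.
\]
The next two propositions are proved in Section \ref{sec:est}. Both assume the first condition of \eqref{scales}.

\begin{proposition}\label{prop:key}
Let $w\in\mathbf W$ and $s\le t$ satisfy $N\eta_s\ge\lambda^{-\tau/2}$, and set $\sigma_s:=t+(N\eta_s)^{-1}$. Then
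\[
\|R\|_\infty^2\prec\sigma_s\,,\qquad\max_x\|G_x\|_4^4\prec\sigma_s/\eta_s\,,\qquad\|T-\Theta\|\prec\sigma_s^{1/5}/\eta_s\,,\qquad\Xi\prec\V_{\eta_s}\,.
\]
\end{proposition}

\begin{proposition}\label{prop:decay}
Under the same assumptions, for every $\epsilon>0$, the entries $G_{xy}$ with $|x-y|\ge\lambda^{-\epsilon}\ell_{\eta_s}$ are negligible w.o.p.
\end{proposition}

In the rest of this section we abbreviate $\V:=\V_\eta$ and $\nu:=\nu_\eta$, and set
\[
\delta:=\zeta^2\eta\,,\qquad s_0:=t-\delta\,,\qquad\theta:=\lambda+\eta/t\,,\qquad\sigma:=t+2\zeta/(N\eta)\,.
\]
The points $z,z_1,z_2$ lie in $\mathbf D$, or within distance $\frac12\im z'$ of some $z'\in\mathbf D$. We use the characteristics ending at these points. Their imaginary parts agree with $\eta+t-s$ up to a factor $C\zeta$, and in this section $\eta_s$ stands for $\eta+t-s$. We write $X\prec_*Y$ or $X=\OO_*(Y)$ if $X\prec\zeta^CY$. Here $C$, and the exponent $c$ in $\theta^c$ and $\lambda^c$ below, do not depend on $\kappa$ or $k$. Note that
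\begin{equation}\label{small}
\V_t\le C\theta^{1/2}\V\,,\qquad\sigma(N+\V)\prec_*\theta^c\V\,.
\end{equation}
In Sections \ref{sec:prod}--\ref{sec:freeze} the only upper bound on $\eta$ that we use is $\delta\le t$, and $E$ may be any point of $I'$.

\subsection{Products of two Green functions}\label{sec:prod}
Let $\sharp$ denote either complex conjugation or the identity. Since $|G_{xy}|^2\prec|R_{xy}|^2+\Pi_{xy}$, the bound on $\Xi$ gives
\begin{equation}\label{HS}
\|G_1\circ G_2^\sharp-M_1\circ M_2^\sharp\|_2^2\prec_*\V_{\eta_s}\,,\qquad\|G_j\|_4^4\prec_*N+\V_{\eta_s}\,.
\end{equation}
Set $S_{12}:=M_1\circ\bar M_2$ and $\Theta_{12}:=S_{12}(1-sS_{12})^{-1}$.

\begin{lemma}\label{lem:cube}
For $s\le t$ we have
\[
\tr(G_1\circ\bar G_2)^3=\tr\Theta_{12}^3+\OO_*(\theta^c\V_{\eta_s}/\eta_s)\,,\qquad\|G_1\circ G_2\|_{(3)}^3\prec_*\V_t/t+\theta^c\V_{\eta_s}/\eta_s\,.
\]
\end{lemma}
\begin{proof}
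We use $\|A\|_{(3)}^3\le\|A\|\|A\|_2^2$. The second claim follows by taking $A=G_1\circ G_2-M_1\circ M_2$ and using Lemma \ref{lem:had}, \eqref{HY} and \eqref{HS}.

For the first claim, let $\Delta:=G_1\circ\bar G_2-\Theta_{12}$. We have $\|S_{12}\|\le\max_j\|S_j\|$ and $\|S_{12}-S_1\|\le C\zeta\eta/t^2$. Hence $|1-s\hat S_{12}(q)|\ge c\zeta^{-2}(1-s\hat S_1(q))$, and \eqref{Theta} holds for $\Theta_{12}$ with $\prec_*$. By \eqref{HS} and H\"older's inequality, it remains to show that $\|\Delta\|\prec_*\lambda^c/\eta_s$.

Let $s\le s_0$, so that $|w_1-w_2|\ll\eta_s$. As a function of $(w_1,\bar w_2)$, the matrix $\Delta$ is holomorphic on a bidisc of radius $c\eta_s$ centred on the set $w_1=w_2$. It is bounded there by $C/\eta_s$, by the Schur test. On the set $w_1=w_2$ it is bounded by $\lambda^c/\eta_s$, by Proposition \ref{prop:key}. This set is the real plane in the coordinates $(w_1+\bar w_2)/2$ and $(w_1-\bar w_2)/2\ii$. The two-constants theorem, applied in each coordinate, gives $\|\Delta\|\le\lambda^{c}/\eta_s$ near the centre, with a smaller $c$.

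For $s\ge s_0$, subtract $\dot\Theta_{12}=\Theta_{12}^2$ from \eqref{riccati}. The norms of $G_1\circ\bar G_2$ and $\Theta_{12}$ are at most $C/\min_j\im z_{j,s}$. So Gronwall's inequality on $[s_0,t]$ loses only a factor $\zeta^C$.
\end{proof}

\subsection{The Wick rule}
Let $\tR_j:=\tT_j-\tS_j$.

\begin{lemma}\label{lem:wick}
For $s\le t$ we have
\[
\tr\tR_1\overline{\tR_2}=2\tr(\Theta_{12}^2-S_{12}^2)+\OO_*(\theta^c\V)\,,\qquad\tr\tR_1\tR_2=\OO_*(\theta^c\V)\,.
\]
\end{lemma}
\begin{proof}
We apply \eqref{dA} to $\tT_1$ and $\tT_2^\sharp$. The It\^o correction of $\tr\tR_1\tR_2^\sharp$ is exactly $4\tr(G_1\circ G_2^\sharp)^3$. By Lemma \ref{lem:cube} and $\partial_s\Theta_{12}^2=2\Theta_{12}^3$, its time integral gives the right-hand sides. Up to exchanging the indices, three other terms appear.

The first is $\tr\tT_1^2\tR_2^\sharp$. Since $\|\tT^2\|_2^2\le\|\tT\|\|\tT\|_{(3)}^3$, it is $\OO_*(\lambda^c\V_{\eta_s}/\eta_s)$, and its integral is $\OO_*(\lambda^c\V)$.

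The second is $2\sum_{x,y}(G_1\xi_1G_1)_{xy}G_{1,xy}\tR^\sharp_{2,xy}$. By \eqref{majorant} and \eqref{HS}, it is $\OO_*\big(\eta_s^{-1}(\sigma(N+\V)\V)^{1/2}\big)$. This suffices by \eqref{small}.

The third is a martingale with rate $4\|\diag(G_1(G_1\circ\tR_2^\sharp)G_1)\|^2\prec_*\eta_s^{-3}\|G_1\circ\tR_2\|_2^2$. We have
\[
\|G_1\circ\tR_2\|_2^2\prec\sum_{x,y}\big(|R_1|^2+\Pi\big)_{xy}\big(|R_2|^4+\Pi|R_2|^2\big)_{xy}\prec\sigma(\Xi_2+N)\prec_*\theta^c\V\,,
\]
where all operations in the sum are entrywise. Since $\eta^{-2}\le\V$, the martingale is $\OO_*(\theta^c\V)$.
\end{proof}

\subsection{Restarting the flow}\label{sec:freeze}
Let $\mathbf B:=\{z:|z-E|\le c_1\delta\}$, with $c_1$ a small constant. This disc is much larger than $\mathbf D$ and crosses the real axis. For $z\in\mathbf B$, the characteristic from $w(z)$ satisfies $\im z_{s_0}\asymp\delta$.

\begin{lemma}\label{lem:freeze}
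On an $\mathcal F_{s_0}$-measurable event of overwhelming probability, there is an $\mathcal F_{s_0}$-measurable vector $h=h(z)$, holomorphic in $z\in\mathbf B$, such that
\[
m+h=\diag(H_{s_0}-z_{s_0}-\delta h)^{-1}\,,\qquad\|h\|_\infty\le\sigma^{1/4}\,,\qquad\|h\|_\infty\prec\sigma^{1/2}\,.
\]
\end{lemma}
\begin{proof}
Consider the map $h\mapsto\diag G^h-m$, where $G^h:=(H_{s_0}-z_{s_0}-\delta h)^{-1}$. Its value at $0$ is $\xi_{s_0}$, and its derivative is $\delta\,G^h\circ G^h$. If $\|h\|_\infty\le\sigma^{1/4}$, then $G^h=G+GKG$ with $\|K\|\le2\delta\sigma^{1/4}$. By Lemma \ref{lem:had} and the Schur test, the derivative has norm at most $\lambda^c$ on $\ell^2$ and at most $C$ on $\ell^\infty$. By interpolation, it has norm at most $1/2$ on $\ell^p$ for each fixed $p\in[2,\infty)$. For large $p$ we have $\|\xi_{s_0}\|_p\le\sigma^{1/4}/2$, so the map is a contraction of the ball $\|h\|_p\le\sigma^{1/4}$. The fixed point is holomorphic in $z$. It satisfies $\|h\|_\infty\le2\|\xi_{s_0}\|_p\prec N^{1/p}\sigma^{1/2}$ for every fixed $p$.
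\end{proof}

Since $|\Phi|\le N$, we may and do work on this event. For $s\in[s_0,t]$ define
\[
\bm m:=m+h\,,\qquad Z_s:=z+(t-s)\bm m\,,\qquad\bG:=(H_s-Z_s)^{-1}\,,\qquad\bm\xi:=\diag\bG-\bm m\,.
\]
Set also $\bT:=\bG\circ\bG$ and $\bR:=\bT-\tS$. Then $\bG_t=G(z)$, the equations \eqref{flow} and \eqref{dA} hold for $\bG$ with $\bm\xi$ in place of $\xi$, and now $\bm\xi_{s_0}=0$.

We have $\bG=G+GKG$ with $\|K\|\prec\sigma^{1/2}\im z_s$. So every product $\bG K'\bG$ has the form $GK''G$ with $\|K''\|\le4\|K'\|$, and the bounds of Lemma \ref{lem:ineq} carry over to $\bG$. By \eqref{majorant}, \eqref{small} and \eqref{HS},
\begin{equation}\label{transfer}
\|\bG\circ\bG^\sharp-G\circ G^\sharp\|_2^2\prec_*\theta^c\V\,.
\end{equation}
Consequently Lemma \ref{lem:wick} holds with $\bR_j$ in place of $\tR_j$, and
\begin{equation}\label{bold}
\|\bG-M\|_\infty^2\prec\sigma\,,\quad\|\bT\|+\|\bR\|\prec\frac{\lambda^c}{\im z_s}\,,\quad\|\bR\|_2^2\prec_*\V\,,\quad\|\bT\|_{(3)}^3\prec_*\frac{\theta^c\V}\eta\,.
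\end{equation}
We shall also need $\Sigma:=\tS\circ\bG$. We have $\|\tS\circ M\|^2\prec\lambda^{2d-6}\asymp\V_t/(Nt)$ and $\|\tS\circ(\bG-M)\|_2^2\prec N\sigma$. Since $\|\bG\|_2^2\prec_*N/\eta$, it follows that
\begin{equation}\label{Sigma}
\|\Sigma\bG\|_2^2\prec_*\theta^c\V/\eta^2\,,\qquad\|\diag(\bG\Sigma\bG)\|^2\prec_*\theta^c\V/\eta^3\,.
\end{equation}

The vector $\bm\xi$ still contains a large linear response to the nearby potential. We remove it by setting
\[
a:=\tS(B_s-B_{s_0})\,,\qquad b:=\bm\xi+a\,,\qquad\mu:=-\int_{s_0}^s\bR\,\dd B\,.
\]
From $\dd\bm\xi=-\bT\,\dd B+\bT\bm\xi\,\dd s$ we get
\begin{equation}\label{db}
\dd b=\dd\mu+\bT(b-a)\,\dd s\,.
\end{equation}
The vector $a$ is Gaussian, with $\|a\|_\infty^2\prec\delta$.

\begin{lemma}\label{lem:b}
For $s\in[s_0,t]$ we have
\[
\|\mu\|^2+\|b\|^2\prec_*\eta\V\,,\qquad\|b-\mu\|^2\prec_*\theta^c\eta\V\,,\qquad\|\bT a\|^2\prec_*\theta^c\V/\eta\,.
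\]
\end{lemma}
\begin{proof}
The rate of $\mu$ is $\|\bR\|_2^2$, which gives the bound on $\mu$. Let $Y:=\bT a=\diag(\bG a\bG)$. It vanishes at time $s_0$. By \eqref{dA}, its drift is
\[
\bT Y+2\big(\bG\circ(\bG a\bG)\big)\bm\xi-2\diag(\bG\Sigma\bG)\,,
\]
where the last term is the covariation of $\bT$ and $a$. By the Schur test, the middle term has norm $\OO_*\big(\eta^{-3/2}(\|b\|+(N\eta)^{1/2})\big)$. The rate of the martingale part of $Y$ is at most
\[
2\|\bT\tS\|_2^2+8\|\bG\|_4^2\|\bG a\bG\|_4^2\prec_*\V/t^2+(N+\V)/\eta\,.
\]
Here we used $\bT\tS=\bR\tS+\tS^2$, \eqref{HY} and \eqref{majorant}. Now $\int\|\bT\|\,\dd s\le1/2$ w.o.p., and $N+\V\le C\theta\V/\eta$. With \eqref{Sigma} we obtain
\[
\sup_s\|Y\|\prec_*\eta^{-1/2}\sup_s\|b\|+(\theta^c\V/\eta)^{1/2}\,.
\]
On the other hand, \eqref{db} gives $\sup\|b-\mu\|\le\lambda^c\sup\|b\|+\delta\sup\|Y\|$. Since $\zeta^C\eta^{1/2}\ll1$ for small $\kappa$, these two inequalities give the three claims.
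\end{proof}

The martingale part of $\langle\mu_1,\mu_2^\sharp\rangle$ has rate $\OO_*(\lambda^c\V/\eta)$, and its drift is $\tr\bR_1\bR_2^\sharp$. By Lemmas \ref{lem:wick} and \ref{lem:b}, and since $\eta^2\V\ge1$, we conclude that
\begin{equation}\label{bb}
\langle b_1,\bar b_2\rangle=2\int_{s_0}^s\tr(\Theta_{12}^2-S_{12}^2)\,\dd u+\OO_*(\theta^c\eta\V)\,,\qquad\langle b_1,b_2\rangle=\OO_*(\theta^c\eta\V)\,.
\end{equation}

\subsection{The log-determinant}
From now on $\eta\le\lambda^{2+\tau}$, so that $\theta\le2\lambda^\tau$. Call a random function of $z$ \emph{regular} if it is holomorphic on $\mathbf B$ and all of its $L^p(\mathbb P)$ norms are $\OO_p(\lambda^{-C})$ there. We use the same word for functions of $(z_1,\bar z_2)$ with $z_1,z_2\in\mathbf B$. For a regular function $F$ and $z\in\mathbf D$, Cauchy's inequality gives
\begin{equation}\label{kill}
(\im z)^k\partial_z^kF(z)\prec\lambda^{-C}\zeta^{-k}\,.
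\end{equation}
This is negligible for large $k$.

\begin{lemma}\label{lem:ab}
For $s\in[s_0,t]$, the function $\langle a,b\rangle$ equals a regular function up to an error $\OO_*(\theta^c\eta\V)$.
\end{lemma}
\begin{proof}
Let $\E_0:=\E[\,\cdot\,|\mathcal F_{s_0}]$. Given $\mathcal F_{s_0}$, the vector $b$ is a function of the Gaussian vector $B_s-B_{s_0}$, with Jacobian $-\bR$. So the gradient of $\langle a,b\rangle$ is $\tS b-\bT a+\tS a$. By Lemma \ref{lem:b} and \eqref{HY}, its squared norm is $\OO_*(\theta^c\V/\eta)$. The $L^p$ Gaussian Poincar\'e inequality shows that $\langle a,b\rangle-\E_0\langle a,b\rangle\prec_*(\theta^c\V)^{1/2}$, which is small enough.

Gaussian integration by parts gives $\E_0\langle a,b\rangle=(s-s_0)\big(\tr\tS^2-\E_0\tr\tS\bT\big)$. The function $\tr\tS^2$ is regular, and so is $\tr\tS\bT$ at time $s_0$. By \eqref{dA},
\[
\partial_s\E_0\tr\tS\bT=\E_0\tr\tS\bT^2+2\E_0\langle\diag(\bG\Sigma\bG),b\rangle-2\E_0\langle\diag(\bG\Sigma\bG),a\rangle\,.
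\]
It suffices to bound the right-hand side by $\OO_*(\theta^c\V/\eta)$. For the first term, this follows from H\"older's inequality, \eqref{HY} and \eqref{bold}. For the second, it follows from \eqref{Sigma} and Lemma \ref{lem:b}. In the third we integrate by parts again:
\[
\E_0\langle\diag(\bG\Sigma\bG),a\rangle=-(s-s_0)\,\E_0\Big[2\tr(\Sigma\bG)^2+\sum_{x,y,u,v}\tS_{uv}\tS_{xy}\bG_{ux}\bG_{xv}\bG_{vy}\bG_{yu}\Big]\,.
\]
The trace is $\OO_*(\theta^c\V/\eta^2)$ by \eqref{Sigma}. Let $\mathbf T:=\bG\circ\bar\bG$. In the sum we use $2|\bG_{ux}\bG_{xv}\bG_{vy}\bG_{yu}|\le\mathbf T_{ux}\mathbf T_{vy}+\mathbf T_{xv}\mathbf T_{yu}$. This bounds it by
\[
\tr(S\mathbf T)^2\le\big(\|S\|\|\mathbf T-S\|_2+\|S^2\|_2\big)^2\prec_*\V/t^2\le\theta^2\V/\eta^2\,.\qedhere
\]
\end{proof}

The matrix $H_s-Z_s$ has negative definite imaginary part, so $F_s:=\tr\log(H_s-Z_s)$ is well defined. By It\^o's formula,
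\[
\dd F_s=\langle\bm m+\bm\xi,\dd B\rangle+\tfrac12\big(\langle\bm m,\bm m\rangle-\langle\bm\xi,\bm\xi\rangle\big)\dd s\,.
\]
We insert $\bm\xi=b-a$. The initial value $F_{s_0}$ is regular, and so are all terms that involve only $\bm m$ and $a$. By \eqref{bb} and Lemma \ref{lem:ab},
\begin{equation}\label{logdet}
\tr\log(H-z)=\text{regular}+\mathcal M(z)+\OO_*(\theta^c\nu)\,,\qquad\mathcal M(z):=\int_{s_0}^t\langle b,\dd B\rangle\,.
\end{equation}
By \eqref{bb}, the bracket $[\mathcal M(z_1),\mathcal M(z_2)]$ is $\OO_*(\theta^c\nu)$. For the conjugate bracket we use that $\Theta_{12}^2$ is the second derivative in $s$ of $-\log(1-sS_{12})$. Since $s_0\|S_{12}\|\le1-c\delta/t$ for $z_1,z_2\in\mathbf B$, the boundary terms at time $s_0$ are regular. Thus
\begin{equation}\label{bracket}
\big[\mathcal M(z_1),\overline{\mathcal M(z_2)}\big]=-2\sum_q\log\big(1-t\hat S_{12}(q)\big)+\text{regular}+\OO_*(\theta^c\nu)\,.
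\end{equation}

\subsection{The diffusion modes}
Let $S,M,\gamma$ now refer to $w(E)$, so that $\gamma=\pi\varrho_Et(1+\OO(t))$ and $t\hat S(0)=1$. For $z_1,z_2\in\mathbf B$ we have $t\|S_{12}-S\|\le C\delta/t$. Suppose that $\sD q^2\ge C_1\delta$, with $C_1$ large. Then Lemma \ref{lem:free}(iii) gives $\re(1-t\hat S_{12}(q))\ge c\delta/t$. So these modes make a regular contribution to \eqref{bracket}.

There remain $\OO_*(\nu)$ modes with $\sD q^2\le C_1\delta$. The resolvent identity gives $\hat S_{12}(0)=(m_1-\bar m_2)/(w_1-\bar w_2)$, whence
\[
1-t\hat S_{12}(0)=\frac{z_1-\bar z_2}{w_1-\bar w_2}=\frac{-\ii(z_1-\bar z_2)}{2\gamma}\big(1+\OO(\delta/t)\big)\,.
\]
By Lemma \ref{lem:free}(ii) and (v),
\begin{align*}
t\big(\hat S_{12}(0)-\hat S_{12}(q)\big)&=\frac t2\sum_x(q\cdot x)^2|M_{0x}|^2+\OO_\prec\Big(\frac{q^4}{t^4}+\frac{q^2\delta}{t^3}\Big)\\
&=\frac{\sD q^2}{2\gamma}\big(1+\OO_\prec(\delta/t+t)\big)\,.
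\end{align*}
Therefore, for these modes,
\begin{equation}\label{modes}
2\gamma\big(1-t\hat S_{12}(q)\big)=\big(\sD q^2-\ii(z_1-\bar z_2)\big)\big(1+\OO_*(\theta)\big)\,.
\end{equation}

\subsection{Conclusion of the proof}
We have $\Phi(z)=-\frac{(\im z)^k}{(k-1)!}\partial_z^k\tr\log(H-z)$. Apply this operator to \eqref{logdet}, and in both variables to \eqref{bracket}, using Cauchy's formula on circles of radius $\frac12\im z$. The errors grow only by a constant factor. The regular terms become negligible by \eqref{kill}. The modes in \eqref{modes} produce the corresponding terms of \eqref{K}, and the remaining terms of \eqref{K} are negligible for large $k$. We conclude that for $z,z_1,z_2\in\mathbf D$,
\begin{equation}\label{final}
\begin{gathered}
\Phi(z)=\mathcal N(z)+\OO_*(\theta^c\nu)\,,\\
\big[\mathcal N(z_1),\overline{\mathcal N(z_2)}\big]=\mathcal K(z_1,z_2)+\OO_*(\theta^c\nu)\,,\qquad[\mathcal N(z_1),\mathcal N(z_2)]=\OO_*(\theta^c\nu)\,,
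\end{gathered}
\end{equation}
where $\mathcal N(z)$ is the terminal value of a continuous martingale starting from zero. Note that $\mathcal K\prec_*\nu$.

\emph{Small tori.} Suppose that $\nu\le\zeta^{C_2}$ for a constant $C_2$, and choose $\kappa$ small depending on $C_2$. Then all errors in \eqref{final} are $\OO_\prec(\lambda^c)$. The covariance formulas follow. The convergence in law follows from the martingale central limit theorem.

\emph{Large tori.} Let $r:=\lceil\zeta^2\ell_\eta\rceil$ and $L':=\lceil\zeta^3\ell_\eta\rceil$, and suppose that $L\ge L'$. Let $G^{(x)}$ be the Green function of the restriction of $H$ to the cube of radius $r$ around $x$. By the resolvent identity, $G_{xx}-G^{(x)}_{xx}$ is a sum of terms $\pm G^{(x)}_{xy}G_{y'x}$ with $y'$ outside the cube. By Proposition \ref{prop:decay} it is negligible w.o.p., and by Cauchy's formula so are its derivatives in $z$.

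The variable $G^{(x)}_{xx}$ depends only on the potential in the cube. Hence a joint cumulant of $n$ such variables vanishes unless their cubes form a connected set. It follows that, for each fixed $n$, a joint cumulant of $n$ values of $\Phi$ or $\bar\Phi$ equals $(L/L')^d$ times the same cumulant on the torus of side $L'$, up to a negligible error. By Poisson summation in \eqref{K}, the same relation holds for $\mathcal K$.

The torus of side $L'$ satisfies \eqref{scales} with $\tau/2$ in place of $\tau$, and it has $\OO(\zeta^{3d})$ active modes. Since $(L/L')^d\le\nu$, the covariance formulas for $L$ follow from those for $L'$.

Finally, by \eqref{final} on the small torus, the $n$th cumulant of $X$ on the large one is $\OO_n(\nu\zeta^{C_3n})$, where $C_3$ does not depend on $n$ or $C_2$. Choose $C_2>6C_3+3d$. If $\nu\ge\zeta^{C_2}$, then $L\ge L'$ and all cumulants of $X/\sqrt\nu$ of order $n\ge3$ tend to zero. This proves Theorem \ref{thm:green}.\qed

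\section{Correlation of general functions: proof of Theorem \ref{thm:main}}\label{sec:general}
We first bound the fluctuations near and above the scattering rate. Let $0<\tau_1\le\tau/2$ be small, and set $\eta_1:=\lambda^{2+\tau_1}$.

\begin{lemma}\label{lem:large}
There is a constant $C$, independent of $\tau_1$, such that
\[
\var\tr G(z)\le\lambda^{-C\tau_1}\V_t(1+y)^{-4}
\]
whenever $y:=\im z\ge\eta_1/2$ and $|\re z-E|\le4y$.
\end{lemma}
\begin{proof}
By the Gaussian Poincar\'e inequality and translation invariance, $\var\tr G\le tNU(z)$, where $U(z):=\E|(G^2)_{00}|^2$. The trivial bound $U\le y^{-4}$ settles the case $y\ge1/|\log\lambda|$. For smaller $y$ we must show that $U\le\lambda^{2d-6-C\tau_1}$.

First let $y=\eta_1/2$ and $\re z\in I'$. Apply Section \ref{sec:freeze} at the energy $\re z$, with $\eta=y$ and $\delta=t$. Then $s_0=0$, $h=0$, $\zeta\asymp\lambda^{-\tau_1/2}$, and
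\[
\diag G(z)=m-\tS B_t+b\,.
\]
We differentiate this identity in $z$. We have $|\partial_zm|\le C$. By Lemma \ref{lem:free}(ii),
\[
\E\|\partial_z\tS B_t\|^2\prec tN\sum_x(1+|x|)^2\Pi_{0x}^2\prec N\lambda^{2d-6}\,.
\]
By Lemma \ref{lem:b} and Cauchy's formula, $\E\|\partial_zb\|^2\prec_*\V_y/y\prec_*N\lambda^{2d-6}$. This proves the bound on $U$ on the segment $I'+\ii\eta_1/2$.

The function $\log U$ is subharmonic on the half-plane $\im z\ge\eta_1/2$, and it is at most $C|\log\lambda|$ there. Seen from $z$, the part of the boundary outside the segment has harmonic measure $\OO(y)$. So the bound extends to $y\le1/|\log\lambda|$, at the cost of a constant factor.
\end{proof}

Fix $\tau_1$ with $C\tau_1\le\tau/8$. Choose $\kappa\le\tau/2$, and then $k\equiv1\pmod4$, so that Theorem \ref{thm:green} holds with $\tau_1$ in place of $\tau$. By polarization, it suffices to compute the variance of $\tr\varphi(H)$, where $\varphi$ is a linear combination of the two rescaled test functions. We have $\|\varphi^{(j)}\|_{L^1}\le C_j\eta^{1-j}$. If $c<\kappa$, then $\varphi$ is supported within distance $\zeta\eta$ of $E$.

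We use Calder\'on's reproducing formula in the form
\begin{equation}\label{calderon}
\tr\varphi(H)=\frac1\pi\re\int_0^\infty\frac{\dd y}y\,\Psi(y)\,,\qquad\Psi(y):=\int\varphi'(x)\Phi(x+\ii y)\,\dd x\,.
\end{equation}
It follows from $(x-z)^{-k}=\frac{\ii^k}{(k-1)!}\int_0^\infty u^{k-1}e^{-\ii u(x-z)}\dd u$ and Fourier inversion. We split the integral over $y$ into four ranges.

\emph{The range $y\le\eta/\zeta$.} Integrating by parts $k-1$ times gives $|\Psi(y)|\le CN(y/\eta)^{k-1}$. This range is negligible for large $k$.

\emph{The range $\zeta\eta\le y\le\eta_1$.} We have $\Psi=-\int\varphi\,\partial_x\Phi$. Theorem \ref{thm:green} on the scale $y$ and Cauchy's formula give $\var\Psi(y)\le C\eta^2\V_y\le C(\eta/y)^{1/2}\nu_\eta$. So this range has standard deviation $\OO(\zeta^{-1/4}\nu_\eta^{1/2})$.

\emph{The range $y\ge\eta_1$.} In the same way, Lemma \ref{lem:large} gives $\var\Psi(y)\le C\lambda^{-\tau/8}\eta^2\V_t(1+y)^{-4}$. Since $\eta^2\V_t\le\lambda^{\tau/2}\nu_\eta$, this range has standard deviation $\OO(\lambda^c\nu_\eta^{1/2})$.

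\emph{The range $\eta/\zeta\le y\le\zeta\eta$.} This contribution has the form $X=\re\int\Phi\,\dd\mathfrak m$, where $\mathfrak m$ is supported in $\mathbf D$ and has total variation $\OO(\log\zeta)$. By Theorem \ref{thm:green} and \eqref{K},
\[
\var X=\frac1{\pi^2}\int_0^\infty u\,\mathcal P(u)|\hat\varphi(u)|^2J(u)^2\,\dd u+\OO(\lambda^c\nu_\eta)\,,\qquad J(u):=\frac1{(k-1)!}\int_{u\eta/\zeta}^{u\eta\zeta}v^{k-1}e^{-v}\dd v\,.
\]
We have $0\le J\le1$, and $J=1+\OO(\zeta^{-1/2})$ for $\zeta^{-1/2}\le u\eta\le\zeta^{1/2}$. Also $\mathcal P(u/\eta)\asymp1+(\nu_\eta-1)u^{-d/2}$, and $|\hat\varphi(u/\eta)|\le C\eta(1+|u|)^{-2}$. So replacing $J$ by $1$ costs $\OO(\zeta^{-1/4}\nu_\eta)$.

Adding the four ranges proves \eqref{AS}. The estimate on $\mathcal P$ shows that $\var X_0(f)\asymp\nu_\eta$ for $f\ne0$. The convergence in law follows from the last part of Theorem \ref{thm:green}, applied along subsequences.\qed

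\section{Estimates on the Green function: proofs of Propositions \ref{prop:key} and \ref{prop:decay}}\label{sec:est}
In this section $\eta_s=\im z_s$ again, and $\ell_s:=\ell_{\eta_s}$. A direct comparison of $T$ with $\Theta$ is unstable, since errors in the low modes are amplified by the equation $\dot T=T^2$. We therefore use the Ward identity for the row sums of $T$, and compare only the Dirichlet forms
\[
\cE:=\diag(T\mathbf 1)-T\,,\qquad\cE^0:=\mathsf p-\Theta\,,\qquad\mathsf p:=\hat\Theta(0)=\im m/\eta_s\,.
\]
Here the vector $T\mathbf 1=\diag\im G/\eta_s$ acts as a diagonal matrix. As in the Kubo-Greenwood formula, for real $\phi$ we have
\[
\cE(\phi):=\langle\phi,\cE\phi\rangle=\tfrac12\sum_{x,y}T_{xy}(\phi_x-\phi_y)^2=\tfrac12\|[\phi,G]\|_2^2\,.
\]
Since $\Theta$ has nonnegative entries, $\|\cE^0\|\le2\mathsf p$. By Lemma \ref{lem:free}(iii),
\begin{equation}\label{E0}
\hat\cE^0(q)=\frac{\hat S(0)-\hat S(q)}{(1-s\hat S(0))(1-s\hat S(q))}\ge\frac c{\eta_s}\min\{1,\ell_s^2q^2\}\,.
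\end{equation}
On the orthogonal complement of the constants, define the relative error
\[
Y:=(\cE^0)^{-1/2}\cE(\cE^0)^{-1/2}-1\,.
\]

\subsection{The bootstrap}
Fix a terminal time $s_*$ with $N\eta_{s_*}\ge\lambda^{-\tau/2}$. Fix a small $\epsilon>0$, and in this subsection set $\sigma:=\lambda^{-\epsilon}\sigma_{s_*}$. Let $Q_x:=\|G_x\|_4^4$. We stop the flow at time $s_*$, or earlier if equality is reached in one of
\begin{equation}\label{stop}
\|Y\|\le\sigma^{1/5}\,,\qquad\|\xi\|_\infty\le\lambda^{-\epsilon}\sigma^{1/2}\,,\qquad\max_xQ_x\le\sigma/\eta_s\,.
\end{equation}
At time $0$ we have $Y=0$, $\xi=0$ and $Q_x\prec1$, so the inequalities are strict. Up to the stopping time, Lemmas \ref{lem:ineq} and \ref{lem:had} apply, and
\begin{equation}\label{TTheta}
\|T-\Theta\|\le\|\xi\|_\infty/\eta_s+\|\cE^0\|\|Y\|\le C\sigma^{1/5}/\eta_s\,.
\end{equation}
We show that w.o.p.\ each inequality in \eqref{stop} remains strict.

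\emph{Step 1: the Dirichlet form.} We insert \eqref{dA} into $\cE(\phi)$. The term $T^2$ contributes
\[
\tfrac12\sum_{x,y,v}T_{xv}T_{vy}(\phi_x-\phi_y)^2=\sum_{x,v}(T\mathbf 1)_vT_{xv}(\phi_x-\phi_v)^2-\|\cE\phi\|^2\,,
\]
and $(T\mathbf 1)_v=\mathsf p+\OO(\|\xi\|_\infty/\eta_s)$. The terms containing $\xi$ contribute $\re\tr[\phi,G]^*[\phi,G\xi G]$. Since $[\phi,G\xi G]=[\phi,G]\xi G+G\xi[\phi,G]$, this is at most $4\|\xi\|_\infty\cE(\phi)/\eta_s$ in absolute value. Thus
\[
\dd\cE=(2\mathsf p\cE-\cE^2+\mathcal R)\,\dd s+\sum_v\mathcal A_v\,\dd B_v\,,\qquad|\langle\phi,\mathcal R\phi\rangle|\le C\|\xi\|_\infty\cE(\phi)/\eta_s\,.
\]
Also $\dot\cE^0=2\mathsf p\cE^0-(\cE^0)^2$. Combining the two equations, we find
\begin{equation}\label{dY}
\dd Y=-\tfrac12(\cE^0Y+Y\cE^0)\,\dd s+\OO\big((\|Y\|^2+\|\xi\|_\infty)/\eta_s\big)\dd s+\dd Z\,,
\end{equation}
where $Z$ is the martingale with coefficients $(\cE^0)^{-1/2}\mathcal A_v(\cE^0)^{-1/2}$. The linear part of \eqref{dY} is contracting, because $\cE^0\ge0$.

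To bound the rate of $Z$, let $\cE^0(\phi)=\cE^0(\psi)=1$, and set $A:=[\phi,\bar G]\,G$. Since $[\phi,\bar G]$ is antisymmetric, for any constant $\beta$ we have
\[
\langle\phi,\mathcal A_v\psi\rangle=-\re\sum_{x,y}\bar G_{xy}G_{xv}G_{vy}(\phi_x-\phi_y)(\psi_x-\psi_y)=-2\re\sum_xG_{xv}(\psi_x-\beta)A_{xv}\,.
\]
Split $\psi=\psi^<+\psi^>$ into the Fourier modes with $|q|\le1/\ell_s$ and the others, and take $\beta=\psi_v^<$. By \eqref{E0} and $d\ge2$,
\[
\|\psi^>\|^2\le C\eta_s\,,\qquad|\psi^<_x-\psi^<_v|^2\le\frac CN\sum_{0<|q|\le1/\ell_s}\frac{\eta_s}{\ell_s^2q^2}\le C\eta_s\ell_s^{-d}\log L\,.
\]
Hence
\[
\sum_v\sup_\psi\langle\phi,\mathcal A_v\psi\rangle^2\le C\ell_s^{-d}\log L\,\|A\|_2^2+C\eta_s\sum_{x,v}T_{xv}|A_{xv}|^2\,.
\]
We have $\|[\phi,G]\|_2^2\le C$, so $\|A\|_2^2\le C\eta_s^{-2}$. Cauchy-Schwarz in $v$ and \eqref{basic}, applied to the rows of $A$, bound the last sum by $C(\sigma/\eta_s)^{1/2}\eta_s^{-3/2}$. Since $\ell_s^{-d}\le Ct\eta_s$, the rate of $Z$ is at most $C\sigma^{1/2}/\eta_s$. Therefore $\|Z\|\prec\sigma^{1/4}$.

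Applying Duhamel's formula to $Y-Z$, and using $\int\dd s/\eta_s\prec1$, we get $\|Y\|\prec\sigma^{1/4}$.

\emph{Step 2: the diagonal entries.} We have $\dd\xi=-\tT\,\dd B+\tT\xi\,\dd s$. The $x$th component of the martingale has rate $Q_x$, so it is $\OO_\prec(\sigma^{1/2})$. By Lemma \ref{lem:had}, the Schur test and interpolation, the norm of $\tT$ on $\ell^p$ is at most $C\lambda^{c/p}/\eta_s$. Its time integral is at most $1/2$ for each fixed $p$. Hence $\|\xi\|_p\prec N^{1/p}\sigma^{1/2}$ for all fixed $p$, and so $\|\xi\|_\infty\prec\sigma^{1/2}$.

\emph{Step 3: the $\ell^4$ norm.} Let $K:=\lambda^{-\epsilon/6}$. We claim that for some $\epsilon'>0$,
\[
|\hat\Theta(q)|\le\lambda^{\epsilon'}/\eta_s\qquad\text{for }|q|\ge K/\ell_s\,.
\]
For $|q|\le K^{1/2}t$ this follows from \eqref{denom}, and for larger $q$ from the second bound in Lemma \ref{lem:free}(iii). There are at most $1+C(KL/\ell_s)^d$ other modes. Hence, for real $\phi$,
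\[
\langle\phi,\Theta\phi\rangle\le\frac{\lambda^{\epsilon'}}{\eta_s}\|\phi\|^2+\frac C{\eta_s}\Big(\frac1N+\frac{K^d}{\ell_s^d}\Big)\|\phi\|_1^2\le\frac{\lambda^{\epsilon'}}{\eta_s}\|\phi\|^2+C\lambda^{\epsilon/2}\sigma\|\phi\|_1^2\,.
\]
Take $\phi=T_x$, so that $\|\phi\|^2=Q_x$ and $\|\phi\|_1\le C/\eta_s$. By \eqref{TTheta}, after decreasing $\epsilon'$, we get $\langle T_x,TT_x\rangle\le\lambda^{\epsilon'}\sigma/\eta_s^2$.

Now apply It\^o's formula to $Q_x$. The It\^o correction is at most $6\langle T_x,TT_x\rangle$. By \eqref{basic}, the remaining drift is at most
\[
4Q_x^{3/4}\|G\xi G_x\|_4\le C\lambda^{-\epsilon}\sigma^{5/4}/\eta_s^2\,.
\]
By Cauchy-Schwarz in $y$, the rate of the martingale is at most
\[
16\sum_vT_{xv}\Big|\sum_yG_{vy}\bar G_{xy}T_{xy}\Big|^2\le16\,Q_x\langle T_x,TT_x\rangle\le16\lambda^{\epsilon'}\sigma^2/\eta_s^3\,.
\]
Integrating in time, we get $Q_x\le\sigma/(2\eta_s)$ w.o.p.

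These three steps show that \eqref{stop} holds on $[0,s_*]$ w.o.p. Finally, the drift of $G_{xy}$ is at most $C\|\xi\|_\infty/\eta_s$, and its rate is $\langle T_x,T_y\rangle\le\sigma/\eta_s$. So $\|R\|_\infty\prec\sigma^{1/2}$. Since $\epsilon$ was arbitrary, the first three bounds of Proposition \ref{prop:key} follow.

\subsection{The averaged fourth moment}
We apply It\^o's formula to $\Xi$, which vanishes at time $0$. Let $U_{xy}:=|R_{xy}|^2+\Pi_{xy}$. By \eqref{HY} and \eqref{Theta}, the It\^o correction is at most
\[
C\tr UT^2\prec\|T\|_{(3)}^3+\|\Pi\|_{(3)}^3\prec\V_{\eta_s}/\eta_s+\|T-\Theta\|\|T-\Theta\|_2^2\prec\big(\V_{\eta_s}+\sigma_s^{1/5}\Xi\big)/\eta_s\,.
\]
By \eqref{majorant}, the remaining drift is at most
\[
C\sum_{x,y}U_{xy}|R_{xy}||(G\xi G)_{xy}|\le C\,\Xi^{1/2}\|U\|_2^{1/2}\|G\xi G\|_4\prec\frac{(\sigma_s\Xi(\Xi+N))^{1/2}}{\eta_s}\,,
\]
and we have $N\sigma_s\le C\V_{\eta_s}$. By \eqref{basic}, the rate of the martingale is at most
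\[
C\eta_s^{-3}\|U\circ R\|_2^2\le C\,\Xi\,\V_{\eta_s}/\eta_s\,.
\]
Stop the flow when $\Xi$ reaches $\lambda^{-\epsilon}\V_{\eta_s}$. Since $\int_0^s\V_{\eta_u}\eta_u^{-1}\dd u\le C\V_{\eta_s}$, for small $\epsilon$ the three bounds give $\Xi\prec\lambda^{-\epsilon/2}\V_{\eta_s}$ up to that time. This completes the proof of Proposition \ref{prop:key}.\qed

\subsection{Decay of the Green function}
We now prove Proposition \ref{prop:decay}. It holds at time $0$ by Lemma \ref{lem:free}(ii). Suppose it holds at a time $s_1$. We prove it at a later time $s_2$ for which $\Gamma:=\eta_{s_1}/\eta_{s_2}\le\lambda^{-c_2}$, with $c_2$ a small constant. A bounded number of such steps suffices. Fix $\epsilon>0$, and set $r:=\lambda^{-\epsilon}\ell_{s_2}$.

\emph{Step 1: a weak bound on each row.} We claim that for each $s'\in[s_1,s_2]$ and each $x$, w.o.p.
\begin{equation}\label{tail}
\sum_{y:|x-y|>r}T_{s',xy}\le\lambda^c/\eta_{s'}\,.
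\end{equation}
The matrix $P:=(s'-s_1)T_{s_1}$ is symmetric with nonnegative entries. By the Ward identity and Proposition \ref{prop:key}, its row sums are at most $1-1/(2\Gamma)$. Up to a negligible error, it has range $r_1:=\lambda^{-\epsilon/2}\ell_{s_1}$.

We bound $(1-P)^{-1}$ by Davies' method \cite{Dav}. Let $\phi$ be Lipschitz with constant $c/(r_1\Gamma^{1/2})$. The symmetric part of $e^\phi Pe^{-\phi}$ has entries $P_{xy}\cosh(\phi_x-\phi_y)$, so its norm is at most $1-1/(4\Gamma)$. Hence $(1-P)^{-1}$ decays exponentially on the scale $r_1\Gamma^{1/2}=\lambda^{\epsilon/2}r$, up to a negligible error.

Let $\chi$ be the indicator of $\{y:|x-y|>r\}$, and set $\psi:=T_{s_1}(1-P)^{-1}\chi$. By the above, $\psi_x$ is negligible. Set $\chi_s:=\chi+(s'-s)\psi$ and $u_s:=T_s\chi_s-\psi$. Then $\|\chi_s\|_\infty\le C\Gamma$ and $u_{s_1}=0$. By \eqref{dA},
\[
\dd u_y=\big((Tu)_y+2\re(G\xi G\chi_s\bar G)_{yy}\big)\dd s-2\re\sum_vG_{yv}(G\chi_s\bar G)_{vy}\,\dd B_v\,.
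\]
The term with $\xi$ is $\OO_\prec(\Gamma\sigma_s^{1/2}\eta_s^{-2})$. By \eqref{basic}, the rate of the martingale is $\OO_\prec(\Gamma^2\sigma_s^{1/2}\eta_s^{-3})$. The norm of $T$ on $\ell^\infty$ is at most $C/\eta_s$. Gronwall's inequality gives $\|u_{s'}\|_\infty\prec\Gamma^C\sigma_{s'}^{1/4}/\eta_{s'}$. This proves \eqref{tail} if $c_2$ is small enough.

\emph{Step 2: high moments.} Fix $n$, and set
\[
\Omega_{xy}:=\Big(1+\frac{|x-y|}{nr}\Big)^n\,,\qquad\mathfrak n_s:=\sum_{x,y}\Omega_{xy}T_{xy}\,.
\]
We have $\Omega_{xy}\le e\,\Omega_{xv}$ if $|v-y|\le r$, and $\Omega_{xy}\le2^n(\Omega_{xv}+\Omega_{vy})$ always. By \eqref{tail}, the term $T^2$ contributes at most $(C+C_n\lambda^c)\mathfrak n_s/\eta_s$ to the drift of $\mathfrak n_s$. Here $C$ does not depend on $n$.

For the term with $\xi$, let $A^{>\rho}$ denote the matrix $A$ with the entries at distance at most $\rho$ set to zero. We claim that
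\begin{equation}\label{tame}
\|(G\xi G)^{>6\rho}\|_2\le C\|\xi\|_\infty\eta_s^{-1}\|G^{>\rho}\|_2\,.
\end{equation}
Let $\vartheta$ be the convolution of the indicators of the balls of radii $\rho$ and $2\rho$, divided by the volume of the smaller ball. Then $0\le\vartheta\le1$, $\vartheta(x)=1$ for $|x|\le\rho$, and $\vartheta(x)=0$ for $|x|>3\rho$. By Cauchy-Schwarz, its Fourier coefficients have $\ell^1$ norm at most $C$. So $G'_{xy}:=\vartheta(x-y)G_{xy}$ satisfies $\|G'\|\le C/\eta_s$. Now \eqref{tame} follows from
\[
G\xi G=G'\xi G'+(G-G')\xi G+G'\xi(G-G')\,,
\]
since the first term has range $6\rho$. Integrating the square of \eqref{tame} over $\rho$ against the derivative of the weight, we see that the term with $\xi$ contributes at most $C_n\lambda^c\mathfrak n_s/\eta_s$.

Therefore $\partial_s\E\mathfrak n_s\le C\,\E\mathfrak n_s/\eta_s+1$. By the hypothesis at time $s_1$, we have $\E\mathfrak n_{s_1}\le CN/\eta_{s_1}$. So $\E\mathfrak n_{s_2}\le\lambda^{-C}$, with $C$ independent of $n$. Since $n$ is arbitrary, Markov's inequality shows that the entries of $G_{s_2}$ at distance at least $\lambda^{-\epsilon}r$ are negligible w.o.p. As $\epsilon$ is arbitrary, the proof is complete.\qed

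\appendix
\section{The free Green function: proof of Lemma \ref{lem:free}}\label{sec:free}
The kernel of $M$ is the periodization of $M(x):=\int e^{\ii k\cdot x}(e(k)-w)^{-1}\dd k$, $x\in\Z^d$. Shifting the contour gives $|M(x)|+|\partial_wM(x)|\le Ct^{-2}e^{-ct|x|}$. Since $tL\ge\lambda^{-\tau}$, it suffices to prove the lemma on $\Z^d$. By symmetry we may assume $E>0$.

\emph{Proof of (i), (ii) and (v).} For $2d-4<u<2d$, the level set $\{e=u\}$ is smooth and has nonvanishing Gauss curvature. Indeed, the curvature is a positive multiple of $\sum_j(1-c_j^2)\prod_{i\ne j}c_i$, where $c_j:=\cos k_j$. For $d=2$ this equals $(c_1+c_2)(1-c_1c_2)>0$. For $d=3$ it is clearly positive unless one cosine, say $c_3$, is negative. In that case $c_1+c_2-1>|c_3|$, and positivity follows because $1/c-c$ is convex and decreasing on $(0,1]$.

By stationary phase, $\mathfrak s_u(x):=\int e^{\ii k\cdot x}\delta(e-u)\,\dd k$ satisfies $|\partial_u^j\mathfrak s_u(x)|\le C_j(1+|x|)^{j-(d-1)/2}$. Let $\chi$ be a smooth cutoff, equal to $1$ near $I$ and supported in $(2d-4,2d)$. Then $M(x)$ equals $\int\chi(u)\mathfrak s_u(x)(u-w)^{-1}\dd u$ plus a term that decays rapidly in $x$, uniformly in $w$. Taking $x=0$ gives (i), since $\mathfrak s_u(0)=\varrho_u$ is smooth. Estimating the integral in absolute value, after an integration by parts in the case of $\partial_wM$, gives (ii). By Plancherel's theorem and lattice symmetry, the sum in (v) equals $\frac{q^2}d\int|\nabla e|^2|e-w|^{-4}\dd k$. The coarea formula then gives (v).

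\emph{A sublevel estimate.} Let $\phi(k)=\sum_j(\alpha_j\cos k_j+\beta_j\sin k_j)$, where $(\alpha,\beta)$ is a real unit vector. We claim that, uniformly for $u$ near $I$,
\begin{equation}\label{sublevel}
\int\mathbf 1(|\phi|\le\varepsilon)\,\delta(e-u)\,\dd k\le C\varepsilon^c\,.
\end{equation}
Suppose that $\phi$ vanishes on an open piece of $\{e=u\}$. We may assume that no $\sin k_j$ vanishes there, and use the $c_j$ as coordinates. Differentiate twice along a line on which $c_i+c_j$ and the other coordinates are constant. This gives $|\beta_i|(1-c_i^2)^{-3/2}=|\beta_j|(1-c_j^2)^{-3/2}$ on the line. Since $c_i+c_j>0$, it forces $\beta_i=\beta_j=0$. Differentiating once then gives $\alpha_i=\alpha_j$. So $\phi=\alpha_1u/2\ne0$, a contradiction.

By analyticity and compactness, there is therefore an $n$ such that at every point some tangential derivative of $\phi$ of order at most $n$ is bounded away from zero, uniformly in $u,\alpha,\beta$. Van der Corput's sublevel lemma (see \cite{CCW}) yields \eqref{sublevel}.

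\emph{Proof of (iii) and (iv).} The function $\phi_q(k):=e(k+q)-e(k)$ has the form above, with a coefficient vector of norm comparable to $|q|$. We have
\[
\hat S(0)-\hat S(q)=\frac12\int\frac{\phi_q^2}{|e(k+q)-w|^2|e(k)-w|^2}\,\dd k\,.
\]
Restrict the integral to the set where $|e(k)-\re w|\le t$ and $|\phi_q|\ge\varepsilon|q|$, with $\varepsilon$ a small constant. By \eqref{sublevel}, this set has measure at least $ct$. This gives the lower bound in (iii).

Next, consider $\int|e(k)-w|^{-1}|e(k+q)-w'|^{-1}\dd k$ for $|q|\ge t$, and note that $\int|e-w|^{-1}\dd k\prec1$. Where $|\phi_q|\ge\varepsilon|q|$, one of the two denominators is at least $c\varepsilon|q|$. So this region contributes $\OO_\prec(1/(\varepsilon|q|))$. By \eqref{sublevel}, the rest contributes $\OO_\prec(\varepsilon^c/t+1)$. With $\varepsilon=(t/|q|)^{1/2}$, the integral is $\OO_\prec(t^{-1}(t/|q|)^c)$. This proves the upper bound in (iii). It also proves (iv) for the modes with $|q|$ bounded below.

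For small $|q|$, Feynman's formula expresses the symbol of $M(w)\circ M(w')$ as
\[
\int_0^1\dd\beta\int\frac{\dd k}{(e_\beta(k)-w_\beta)^2}\,,\qquad e_\beta:=e+\beta\phi_q\,,\qquad w_\beta:=(1-\beta)w+\beta w'\,.
\]
The function $e_\beta$ has no critical value near $I$, so its density of states is uniformly smooth there. Hence the inner integral is bounded, and (iv) follows.\qed

\end{document}
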